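\documentclass[12pt]{article}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{On the Nielsen Classes of Generating Tuples of $SL_n(\mathbb{Z})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\sr}{\operatorname{sr}}

\begin{document}

\maketitle

\begin{abstract}
Wiegold conjectured that all generating $k$-tuples of a finite simple group are Nielsen equivalent once $k\geq 3$. For the groups $PSL_n(\F_p)$ this is known when $k$ is large with respect to $n$. We settle the corresponding problem for $SL_n(\Z)$, $n\geq 4$, in the negative: for every $k\geq 3$ there are infinitely many Nielsen classes of generating $k$-tuples in which no tuple has a redundant entry. The same holds for every finite index subgroup $\Gamma$, as soon as $k$ exceeds the number of generators of the pro-finite completion of $\Gamma$.
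\end{abstract}

\section{Introduction}

Let $G$ be a finitely generated group, $d(G)$ its minimal number of generators, and $F_k$ the free group on $x_1,\dots,x_k$. A generating $k$-tuple of $G$ is the same thing as an epimorphism $\rho:F_k\to G$. The orbits of $\Aut(F_k)$ on these epimorphisms are called \emph{Nielsen classes}, and the orbits of $\Aut(F_k)\times\Aut(G)$ are called \emph{$T$-systems}. A tuple is \emph{irreducible} if no tuple in its Nielsen class has an entry which can be omitted. Equivalently, $\ker\rho$ contains no member of a basis of $F_k$.

Wiegold conjectured that a finite simple group has only one Nielsen class of generating $k$-tuples for each $k\geq 3$, and Pak \cite{Pak01} asked the same for all finite groups and all $k>d(G)$; see the survey \cite{Lub11}. Gilman \cite{Gil77} proved the conjecture for $PSL_2(\F_p)$. Avni and Garion \cite{AG08} proved it for the simple groups of Lie type of a given rank when $k$ is large in terms of the rank. In particular, for large $k$ it holds for all the groups $PSL_n(\F_p)$ at once.

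The goal of this paper is to decide the question for the arithmetic group which lies above these finite groups. \emph{Is $\Aut(F_k)$ transitive on the generating $k$-tuples of $SL_n(\Z)$ when $k$ is large? Is it at least true that all long generating tuples are reducible?} As far as we know, this has not been decided for any lattice of high rank.

Irreducible tuples longer than $d(G)$ are known in other groups. Noskov \cite{Nos81} and Evans \cite{Eva07} constructed solvable examples, and Kapovich and Weidmann \cite{KW16} found long inequivalent tuples in random groups. The closest result to ours is that of Minsky and Moriah \cite{MM13}. They obtained primitive-stable, hence irreducible, $k$-tuples with $k\to\infty$ which generate Kleinian groups of bounded rank. In all of these constructions the group is built for the given $k$. Here the group is fixed.

We write $\sr(\gamma)$ for the spectral radius of a matrix, and $|w|$ and $|w|_c$ for the length and the cyclically reduced length of a word. For a pro-finite group, $d(\cdot)$ counts topological generators. Our main result is the following.

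\begin{thm}\label{main}
Let $n\geq 4$, let $\Gamma$ be a subgroup of finite index in $SL_n(\Z)$, and let $k>d(\widehat\Gamma)$.
\begin{itemize}
\item[(a)] For every $R>1$ there is an epimorphism $\rho:F_k\to\Gamma$ such that
\begin{equation}\label{growth}
\sr(\rho(w))\geq R^{|w|_c}\qquad\text{whenever $w$ lies in a proper free factor of $F_k$.}
\end{equation}
In particular, $\rho$ is injective on every proper free factor.
\item[(b)] The irreducible generating $k$-tuples of $\Gamma$ form infinitely many $T$-systems, and hence infinitely many Nielsen classes.
\end{itemize}
\end{thm}

The group $SL_n(\Z)$ is generated by an elementary matrix and a signed cyclic permutation. So for $\Gamma=SL_n(\Z)$ the theorem applies to every $k\geq3$, which is the whole range of Wiegold's conjecture. Our method does not cover $n=3$ (see Section \ref{last}).

Our second result says that these tuples can be made to look reducible in any given finite quotient.

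\begin{thm}\label{second}
In the setting of Theorem \ref{main}, let $s_1,\dots,s_{k-1}$ generate $\Gamma$, and let $\Gamma'$ be a normal subgroup of finite index in $\Gamma$. Then $\rho$ in (a) can be chosen with
$$(\rho(x_1),\dots,\rho(x_k))\equiv(s_1,\dots,s_{k-1},1)\pmod{\Gamma'}.$$
\end{thm}

We turn to an outline of the proof. The starting point is the idea of Lubotzky and Slutsky \cite{LS21} that generating a non-uniform high rank lattice consists of two independent tasks. One has to generate a subgroup of finite index, which takes only a few elements if unipotents are used \cite{SV05}. One also has to generate the pro-finite completion, which by the congruence subgroup property (CSP) is a question about congruence quotients. This is how they obtain
\begin{equation}\label{plus3}
d(\widehat\Gamma)\leq d(\Gamma)\leq d(\widehat\Gamma)+3 .
\end{equation}
We use the same separation for another purpose. The second task imposes only congruence conditions, which are compatible with any amount of ping-pong, as in \cite{MS81,AGS14}. So it remains to carry out the first task by a relation which no proper free factor can see. Our tool for this is a theorem of Venkataramana. By a \emph{transvection} we mean a unipotent matrix $t$ such that $t-1$ has rank one.

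\begin{thm}[\cite{Ven87}, in the form stated in \cite{GM16}]\label{venky}
Let $n\geq3$ and let $\Delta\leq SL_n(\Z)$ be Zariski dense. If $\Delta$ contains a transvection $t$ and a unipotent element $\tau$ with $\langle t,\tau\rangle\cong\Z^2$, then $\Delta$ has finite index.
\end{thm}

The first $k-1$ entries of our tuple generate a Schottky group $\Lambda$. We choose $g\in\Lambda$ given by a complicated word, and a large transvection $u$ such that $u$, $gug^{-1}$ and $g^2ug^{-2}$ are simultaneously triangular. This configuration is taken from Meiri \cite{Mei17}. The last entry is $c=zu$, where $z$ is a suitable element of the centralizer of $g$. Such a $z$ is available because of the high rank. It cancels in $c^{-1}gc$, so it does not disturb the unipotent elements needed for Theorem \ref{venky}. On the other hand, it restores ping-pong for all words except those containing $c^{\pm1}g^jc^{\mp1}$. These subwords never occur in a proper free factor, by a lemma of Whitehead. The use of that lemma to exclude subwords comes from Minsky's work on primitive stability \cite{Min13}.

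\section{Congruence Subgroups and Schottky Subgroups}\label{prelim}

From now on $n\geq4$, $\Gamma$, $k$ and $R$ are as in Theorem \ref{main}, and $r=k-1$. Note that $r\geq d(\widehat\Gamma)\geq2$. We denote by $\Gamma(N)$ the kernel of $SL_n(\Z)\to SL_n(\Z/N\Z)$. We use the Euclidean norm on $V=\R^n$ and the operator norm on matrices. For $y\in V$ and $\psi\in V^*$, the operator $y\otimes\psi$ sends $y'$ to $\psi(y')y$.

We will use two standard facts (see \cite[Window 9]{LS03} and \cite{Vas03}). First, for $p\geq5$, a closed subgroup of $SL_n(\Z_p)$ which maps onto $PSL_n(\F_p)$ is the whole group. Second, by strong approximation \cite{MVW84}, a Zariski dense subgroup of $SL_n(\Z)$ maps onto $SL_n(\Z/m\Z)$ for all $m$ prime to some fixed integer.

\begin{lem}\label{level}
For every $N_0\geq 1$ there is a multiple $N$ of $6N_0$ with $\Gamma(N)\leq\Gamma$ and with the following property. If a finite index subgroup $\Delta\leq\Gamma$ has the same image as $\Gamma$ modulo $N$, and maps onto $SL_n(\F_p)$ for every $p\nmid N$, then $\Delta=\Gamma$.
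\end{lem}

\begin{proof}
By the CSP \cite{BMS67} there is a multiple $N$ of $6N_0$ with $\Gamma(N)\leq\Gamma$. The closure of $\Gamma$ in $\prod_pSL_n(\Z_p)$ is then $G\times\prod_{p\nmid N}SL_n(\Z_p)$, with $G$ open in $\prod_{p\mid N}SL_n(\Z_p)$. The group $G$ has an open normal subgroup which is a finite product of finitely generated pro-$p$ groups. So it has finitely many finite simple quotients, and its Frattini subgroup is open.

For $p\geq 5$ the only finite simple quotient of $SL_n(\Z_p)$ is $PSL_n(\F_p)$. After multiplying $N$ by finitely many primes, we may therefore assume that no $PSL_n(\F_p)$ with $p\nmid N$ is a quotient of $G$. After replacing $N$ by a power, we may assume that the kernel of reduction modulo $N$ on $G$ lies in the Frattini subgroup. Now the closure of $\Delta$ projects onto each factor of the product above, and no two factors have a common finite simple quotient. By Goursat's lemma $\Delta$ and $\Gamma$ have the same closure, and by the CSP they are equal.
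\end{proof}

We fix such an $N$, and elements $s_1,\dots,s_r\in\Gamma$ which generate $\Gamma$ modulo $\Gamma(N)$. All our ping-pong arguments rest on the next estimate.

\begin{lem}\label{pingpong}
Let $0<\varepsilon\leq1$, and for a unit vector $y$ put $D(y)=\{y':\|y'-y\|\leq\varepsilon/4\}$. Let $y_i$ be unit vectors, $\psi_i$ unit functionals, and $A_i,B_i$ operators such that
$$\|A_i-y_i\otimes\psi_i\|\leq\varepsilon^2/16,\qquad\|B_i\|\leq1,\qquad|\psi_i(B_iy_{i+1})|\geq\varepsilon .$$
Then $A_iB_i$ sends each $y\in D(y_{i+1})$ to a vector $ty'$ with $y'\in D(y_i)$ and $|t|\geq\varepsilon/2$. If the hypotheses hold for all $i\in\Z/m\Z$, then $\sr(A_1B_1\cdots A_mB_m)\geq(\varepsilon/2)^m$.
\end{lem}

\begin{proof}
Put $t=\psi_i(B_iy)$. Then $|t|\geq3\varepsilon/4$, and $\|A_iB_iy-ty_i\|\leq\frac54\cdot\frac{\varepsilon^2}{16}\leq|t|\varepsilon/4$. For the last assertion, apply the powers of the product to $y_1$.
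\end{proof}

On $\mathbb{P}(V)$ and $\mathbb{P}(V^*)$ we use the metric $\|y\wedge y'\|/(\|y\|\|y'\|)$.

\begin{defn}
A tuple $a_1,\dots,a_r\in SL_n(\Z)$ is \emph{$R$-Schottky} if the following hold.
\begin{itemize}
\item[(S1)] It freely generates a free group $\Lambda$, and $\|\lambda\|\geq\frac12R^{|\lambda|}$ and $\sr(\lambda)\geq R^{|\lambda|_c}$ for all $\lambda\in\Lambda$.
\item[(S2)] There are compact sets $L\subset\mathbb{P}(V)$ and $L^*\subset\mathbb{P}(V^*)$ such that every limit of a sequence $\lambda_j/\|\lambda_j\|$ with $|\lambda_j|\to\infty$ has the form $\xi\otimes\theta$ with $[\xi]\in L$ and $[\theta]\in L^*$. For every $m\geq1$, each of $L$ and $L^*$ is covered by $(2r)^{m+1}$ sets of diameter at most $(4r)^{-nm}$.
\end{itemize}
\end{defn}

For $b\in\{\pm1,\dots,\pm r\}$ let $y_b=(1,b,\dots,b^{n-1})$, let $\psi_b$ be the second coordinate minus $b$ times the first, and put $t_b=1+y_b\otimes\psi_b$. Since $\psi_b(y_{b'})=b'-b$, the matrix $t_b$ is a transvection, and it remains one modulo every prime.

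\begin{lem}\label{schottky}
For $1\leq i\leq r$ let $\gamma_i\in SL_n(\Z)$ satisfy
\begin{equation}\label{generic}
\psi_i(\gamma_iy_{-i})\neq0,\qquad\psi_{-i}(\gamma_i^{-1}y_i)\neq0 .
\end{equation}
Then the elements $a_i=t_i^{M_i}\gamma_it_{-i}^{M_i'}$ form an $R$-Schottky tuple, provided that $M_i$ and $M_i'$ exceed a bound which depends only on $\gamma_i$, $R$, $r$ and $n$.
\end{lem}

\begin{proof}
Let $\hat y_b,\hat\psi_b$ be the unit multiples of $y_b,\psi_b$, let $\varepsilon=\min_{b\neq b'}|\hat\psi_b(\hat y_{b'})|$, and put $a_{-i}=a_i^{-1}$. By \eqref{generic}, as $M_i,M'_i\to\infty$ the matrix $a_{\pm i}/(M_iM'_i)$ tends to a non-zero multiple of $y_{\pm i}\otimes\psi_{\mp i}$. So for any given $0<\eta\leq\varepsilon^2/16$ and large exponents we can write
$$a_b=\kappa_bA_b,\qquad|\kappa_b|\geq2R/\varepsilon,\qquad\|A_b-\hat y_b\otimes\hat\psi_{-b}\|\leq\eta .$$
If $a_ba_{b'}$ is a reduced word, then $|\hat\psi_{-b}(\hat y_{b'})|\geq\varepsilon$. Lemma \ref{pingpong} with $B_i=1$ now gives (S1).

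For $b'\neq-b$, the letter $a_b$ maps the projective image $[D(\hat y_{b'})]$ into $[D(\hat y_b)]$. Since $\|\wedge^2A_b\|\leq2\eta$, and $\|A_by\|\geq3\varepsilon/8$ on $D(\hat y_{b'})$, it does so with Lipschitz constant at most $25\eta/\varepsilon^2$. We take $\eta$ so small that this is at most $(4r)^{-n}$. Let $L_m$ be the union of the sets $a_{b_1}\cdots a_{b_m}[D(\hat y_{b_{m+1}})]$ over all reduced words of length $m+1$. The $L_m$ decrease, and $L=\bigcap L_m$ has the required covers.

Let $\lambda_j/\|\lambda_j\|\to E$ with $|\lambda_j|\to\infty$. We may assume that all $\lambda_j$ end with the same letter $a_b$. Choose $b'\neq-b$. For $y\in D(\hat y_{b'})$ with $Ey\neq0$, the point $[Ey]=\lim\lambda_j[y]$ lies in $L$ and does not depend on $y$. These $y$ span $V$, so $E$ has rank one and its image is a point of $L$. The transposed matrices satisfy the same estimates, and this gives $L^*$.
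\end{proof}

We can now choose all entries of our tuple but the last. Recall that $v$ is a \emph{cyclic vector} of a matrix $a$ if $v,av,\dots,a^{n-1}v$ is a basis.

\begin{prop}\label{first entries}
There are an $R$-Schottky tuple $a_1,\dots,a_r$ with $a_i\equiv s_i\pmod N$, and a finite set $S$ of primes not dividing $N$, such that:
\begin{itemize}
\item[(i)] $\Lambda=\langle a_1,\dots,a_r\rangle$ is Zariski dense, and maps onto $SL_n(\F_p)$ for all $p\nmid N$ outside $S$;
\item[(ii)] $a_1$ has a cyclic vector modulo every $p\in S$.
\end{itemize}
\end{prop}

\begin{proof}
A coset of a congruence subgroup is Zariski dense, so it contains elements satisfying \eqref{generic}. By Lemma \ref{schottky} we may thus choose the $a_i$ one after the other, each in any prescribed congruence class.

For $a_1$ we need slightly more. Fix a prime $q\nmid N$. Take $\gamma_1\equiv s_1\pmod N$ satisfying \eqref{generic} and having distinct eigenvalues modulo $q$, and take $M_1,M_1'$ divisible by $Nq$. We claim that $a_1$ can be made non-scalar modulo every $p\nmid N$. If $a_1$ is a scalar $\zeta$ modulo $p$, then $\gamma_1\equiv\zeta t_1^{-M_1}t_{-1}^{-M'_1}$ has an eigenspace of dimension at least $n-2\geq2$. So $p$ divides the discriminant of the characteristic polynomial of $\gamma_1$, and $p\neq q$. At each of these finitely many primes $p\nmid N$, one of $\gamma_1$ and $t_1\gamma_1$ is non-scalar. We require $M_1'\equiv0$, and $M_1\equiv0$ or $1$ accordingly, modulo $p$. This proves the claim.

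Let $S_0$ consist of $q$ and of the primes $p\nmid N$ modulo which $a_1$ has a repeated eigenvalue. It is finite, as $a_1\equiv\gamma_1\pmod q$. By Guralnick and Kantor \cite{GK00}, every non-trivial element of a finite simple group belongs to a generating pair. So we can choose $a_2\equiv s_2\pmod N$ such that $a_1$ and $a_2$ generate $SL_n(\F_p)$ for all $p\in S_0$. Choose $a_i\equiv s_i\pmod N$ for $i\geq3$. Then $\Lambda$ is dense in $SL_n(\Z_q)$, hence Zariski dense. By strong approximation, the set $S$ of primes $p\nmid N$ for which $\Lambda$ does not map onto $SL_n(\F_p)$ is finite. It is disjoint from $S_0$, which gives (ii).
\end{proof}

\subsection{Reduction to a Single Generator}

We fix $\Lambda$ and $S$ as in Proposition \ref{first entries}. What is left is to find the last entry.

\begin{thm}\label{last entry}
There exists $c\in\Gamma(N)$ such that:
\begin{itemize}
\item[(i)] $\langle\Lambda,c\rangle$ has finite index in $SL_n(\Z)$;
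\item[(ii)] $\langle\Lambda,c\rangle$ maps onto $SL_n(\F_p)$ for every $p\in S$;
\item[(iii)] the homomorphism $\rho:(x_1,\dots,x_k)\mapsto(a_1,\dots,a_r,c)$ satisfies \eqref{growth}.
\end{itemize}
\end{thm}

\begin{prop}\label{implies}
Theorem \ref{last entry} implies Theorem \ref{main}.
\end{prop}

\begin{proof}
The image of $\rho$ lies in $\Gamma$, because $\Gamma(N)\leq\Gamma$. It satisfies the hypotheses of Lemma \ref{level}, so it equals $\Gamma$. This proves (a).

For an epimorphism $\rho$, let $\mu(\rho)<\infty$ be the infimum of $\sr(\rho(w))$ over all members $w$ of all bases of $F_k$. This number is invariant under $\Aut(F_k)$ and under inner automorphisms of $\Gamma$. By (a) it takes arbitrarily large values on irreducible tuples. Since $\operatorname{Out}(\Gamma)$ is finite by strong rigidity, $\mu$ takes finitely many values on each $T$-system, and (b) follows.
\end{proof}

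\section{Proof of the Main Theorem}\label{proof}

In this section we prove Theorem \ref{last entry}. We identify $\langle x_1,\dots,x_r\rangle$ with $\Lambda$ and write $x=x_k$, so that $F_k=\Lambda*\langle x\rangle$.

\subsection{Words in Proper Free Factors}

The \emph{Whitehead graph} of a cyclically reduced word $w\in F_k$ has the $2k$ letters as its vertices. It has an edge $\{a,b^{-1}\}$ for each subword $ab$ of the cyclic word $w$. Whitehead's lemma (see \cite{Sta99}) states that if $w$ lies in a proper free factor, then this graph is disconnected or has a cut vertex. In other words, it is not $2$-connected.

We call a cyclically reduced word $g\in\Lambda$ \emph{full} if every reduced word of length two in $\Lambda$ is a subword of the cyclic word $g$.

\begin{lem}\label{blocking}
Let $g\in\Lambda$ be full and let $j\neq0$. If a cyclically reduced word $w\in F_k$ contains $xg^jx^{-1}$ or $x^{-1}g^jx$ as a cyclic subword, then $w$ does not lie in a proper free factor.
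\end{lem}

\begin{proof}
By symmetry it suffices to treat $xg^jx^{-1}$. Let $w$ be a shortest counterexample. The subword $g^j$ contributes all edges of the complete graph on the $2r\geq4$ letters of $\Lambda$, with at most one exception. These edges form a $2$-connected graph. The vertex $x$ is joined to the last letter of $g^j$ and to the inverse of its first letter. These two vertices are different, as $g^j$ is cyclically reduced. So the subgraph spanned by all vertices other than $x^{-1}$ is $2$-connected.

By Whitehead's lemma, $x^{-1}$ must then have exactly one neighbour $a$. This means that in $w$ every $x$ is preceded by $a$, and every $x^{-1}$ is followed by $a^{-1}$. Since $w$ is cyclically reduced and is not a power of $x$, the letter $a$ belongs to $\Lambda$. The automorphism which fixes $\Lambda$ and sends $x$ to $a^{-1}x$ deletes these occurrences of $a^{\pm1}$. The resulting word is still cyclically reduced, since a gap $a^{-1}\lambda a$ between $x^{-1}$ and $x$ has $\lambda\neq1$. It still contains $xg^jx^{-1}$, it lies in a proper free factor, and it is shorter than $w$. This is a contradiction.
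\end{proof}

\subsection{An Element of $\Lambda$ and its Centralizer}

Put $Q=\prod_{p\in S}p$. The congruence argument in the next lemma is the one used by Prasad and Rapinchuk \cite{PR03} to produce generic elements.

\begin{lem}\label{choose g}
There is a full word $g\in\Lambda$, not a proper power in $\Lambda$, such that:
\begin{itemize}
\item[(i)] $K=\Q[g]$ is a field of degree $n$ whose only subfields are $\Q$ and $K$;
\item[(ii)] $g$ has a cyclic vector modulo every $p\in S$.
\end{itemize}
\end{lem}

\begin{proof}
By strong approximation there are distinct primes $q_1,q_2\nmid Q$ such that $\Lambda\cap\Gamma(Q)$ maps onto $SL_n(\F_{q_1})\times SL_n(\F_{q_2})$. So we can find $\lambda_0\in\Lambda$ with $\lambda_0\equiv a_1\pmod Q$, whose characteristic polynomial is irreducible modulo $q_1$ and has irreducible factors of degrees $n-1$ and $1$ modulo $q_2$. For any matrix congruent to $\lambda_0$ modulo $Qq_1q_2$, the Galois group of the characteristic polynomial contains an $n$-cycle and an $(n-1)$-cycle. It is therefore $2$-transitive, hence primitive. So such a matrix satisfies (i) and (ii).

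Let $W\in\Lambda$ be full, and let $m$ be a large multiple of the order of $W$ modulo $Qq_1q_2$. The number of letters lost in cyclically reducing $W^m\lambda_0$ is bounded independently of $m$. So the cyclic reduction $g'$ of $W^m\lambda_0$ is full, and it satisfies (i) and (ii), which are invariant under conjugation. Write $g'=g^l$ with $g\in\Lambda$ not a proper power. Then $g$ is full. It commutes with $g'$, so $\Q[g]=\Q[g']$. Finally, a cyclic vector of $g'$ is a cyclic vector of $g$.
\end{proof}

We fix such a $g$. Its centralizer in $M_n(\Q)$ is $K$, and its centralizer in the free group $\Lambda$ is $\langle g\rangle$. Let $\ell:K\to\Q$ be the coefficient of $g^{n-1}$ with respect to the basis $1,g,\dots,g^{n-1}$.

\begin{lem}\label{choose z}
There is $z\in K\cap\Gamma(NQ)$ such that $\ell(g^jz)\neq0$ and $\ell(g^jz^{-1})\neq0$ for all $j\in\Z$.
\end{lem}

\begin{proof}
By (S2), the normalized powers of $g$ accumulate only at operators of rank one. As $g$ is diagonalizable, it has a unique eigenvalue of maximal modulus, and this eigenvalue is real. A field of degree $n\geq4$ with a real place has at least three archimedean places. The group $K\cap\Gamma(NQ)$ has finite index in the unit group of the order $K\cap M_n(\Z)$. By Dirichlet's theorem its rank is at least two.

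We use Schmidt's theorem on norm form equations \cite{Sch72}: a finitely generated $\Z$-submodule of $K$ contains only finitely many elements of norm one, unless its $\Q$-span contains a set $\nu K'$, where $\nu\in K^\times$ and $K'$ is a subfield which is neither $\Q$ nor imaginary quadratic. By Lemma \ref{choose g}(i) this applies to $M_n(\Z)\cap\ker\ell$. So $Y=SL_n(\Z)\cap\ker\ell$ is finite. Finitely many cosets of $\langle g\rangle$ cannot cover an abelian group of rank at least two. We take $z\in K\cap\Gamma(NQ)$ outside $\langle g\rangle Y\cup\langle g\rangle Y^{-1}$.
\end{proof}

\subsection{The Transvection}

For $v\in V$ define a functional $\varphi_v$ by
$$\varphi_v(y)=\det(v,gv,\dots,g^{n-2}v,y).$$
In a complex eigenbasis of $g$ it takes the form
\begin{equation}\label{vandermonde}
\varphi_v(y)=\sum_{i=1}^n c_i\,y_i\prod_{j\neq i}v_j ,
\end{equation}
where $c_i\neq0$, being a non-zero multiple of a Vandermonde determinant. We will use two consequences of this formula.

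First, for $y\neq0$ the polynomial $v\mapsto\varphi_v(y)$ is non-zero. Second, for a rational matrix $A$ let $P_A(v)=\varphi_v(Av)$. Then
\begin{equation}\label{vanishing}
P_A\equiv0\quad\text{if and only if}\quad A\in K\text{ and }\ell(A)=0 .
\end{equation}
Indeed, for $i\neq l$ the monomial $v_l\prod_{j\neq i}v_j$ has coefficient $c_iA_{il}$ in $P_A$. So if $P_A\equiv0$, then $A$ is diagonal in the eigenbasis, that is, $A\in K$. For $A\in K$ we have $P_A(v)=\ell(A)\det(v,gv,\dots,g^{n-1}v)$.

Now put
$$\alpha_+=1,\qquad\beta_+=z,\qquad\alpha_-=z^{-1},\qquad\beta_-=1 .$$
We call a triple $(e,\lambda,e')$, with signs $e,e'$ and $\lambda\in\Lambda$, \emph{admissible} unless $e'=-e$ and $\lambda\in\langle g\rangle$.

\begin{prop}\label{margin}
There are $\varepsilon'>0$ and $v\in\Z^n\setminus\{0\}$, which is a cyclic vector of $g$ modulo every $p\in S$, such that for all admissible triples
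$$|\varphi_v(\alpha_e\lambda\beta_{e'}v)|\geq\varepsilon'\|\lambda\| .$$
\end{prop}

\begin{proof}
For an admissible triple, the polynomial $P_{\alpha_e\lambda\beta_{e'}}$ is non-zero. To see this, suppose first that $\lambda\notin\langle g\rangle$. Then $\alpha_e\lambda\beta_{e'}$ does not commute with $g$, and \eqref{vanishing} applies. If $\lambda=g^j$, then $e'=e$ and $\alpha_e\lambda\beta_{e'}=g^jz^{\pm1}$, and we use Lemma \ref{choose z}. So the zero sets of these countably many polynomials have a union of Lebesgue measure zero.

Next we claim that, for each sign $e$, the set of all $v$ in the unit ball $\mathcal B$ such that $\varphi_v(\alpha_e\xi)=0$ for some $[\xi]\in L$ has measure zero. Put $q_\xi(v)=\varphi_v(\alpha_e\xi)$. The map $\xi\mapsto q_\xi$ is linear and injective. So $\max_{\mathcal B}|q_\xi|$ is bounded below on unit vectors $\xi$. By the Remez inequality \cite{BG73} for polynomials of degree at most $n$, there is a constant $C$ such that
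$$\operatorname{vol}\{v\in\mathcal B:|q_\xi(v)|\leq t\}\leq Ct^{1/n}\qquad(\|\xi\|=1,\ t>0).$$
Take a cover of $L$ as in (S2), and choose a unit vector $\xi_0$ representing a point of each member. If $q_\xi(v)=0$ for some $[\xi]$ in that member, then $|q_{\xi_0}(v)|\leq C'(4r)^{-nm}$, with $C'$ independent of $m$. So the set in question has measure $O((2r)^{m+1}(4r)^{-m})$ for every $m$, which proves the claim. In the same way, the set of $v$ such that $\theta(\beta_{e'}v)=0$ for some $[\theta]\in L^*$ has measure zero.

Choose a real vector $v^0\in\mathcal B$ outside all these null sets. For signs $e,e'$, let $\mathcal K_{e,e'}$ be the closure of $\{\lambda/\|\lambda\|:(e,\lambda,e')\text{ admissible}\}$. By (S2), a point $E$ of this compact set is either one of the $\lambda/\|\lambda\|$, or is $\xi\otimes\theta$ with $[\xi]\in L$ and $[\theta]\in L^*$. In the second case
$$\varphi_v(\alpha_eE\beta_{e'}v)=\varphi_v(\alpha_e\xi)\,\theta(\beta_{e'}v).$$
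In both cases $\varphi_v(\alpha_eE\beta_{e'}v)\neq0$ at $v=v^0$. By compactness, this function has no zero on any of the four sets $\mathcal K_{e,e'}$ for all $v$ near $v^0$. By homogeneity, the same holds for all $v$ in an open cone. The cone contains integer vectors in every congruence class modulo $Q$, so by Lemma \ref{choose g}(ii) we can choose $v$ as required. Compactness gives $\varepsilon'$.
\end{proof}

We fix such a $v$ and write $\varphi=\varphi_v$. Put $v_j=g^jv$, $\varphi_j=\varphi\circ g^{-j}$ and $f(j)=\varphi(g^jv)$, so that $\varphi_i(v_j)=f(j-i)$. Since $g$ is irreducible over $\Q$, the vector $v$ is cyclic over $\Q$. Hence
\begin{equation}\label{zeros}
f(0)=f(1)=\dots=f(n-2)=0,\qquad f(-1)\neq0 .
\end{equation}
Moreover $f(-1)\not\equiv0$ modulo every $p\in S$, since $v_{-1},v_0,\dots,v_{n-2}$ is a basis modulo $p$.

\subsection{The Last Generator}

Let $M$ be a large integer with $M\equiv0\pmod N$ and $M\equiv1\pmod Q$, and define
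$$u=1+M\,v\otimes\varphi,\qquad c=zu .$$
Then $c\in\Gamma(N)$. We verify the three assertions of Theorem \ref{last entry}. Put $X_j=Mv_j\otimes\varphi_j$, so that $g^jug^{-j}=1+X_j$ and
$$X_iX_j=M^2f(j-i)\,v_i\otimes\varphi_j .$$

\begin{proof}[Proof of (i)]
Since $n\geq4$, \eqref{zeros} gives $X_iX_j=0$ for $0\leq i\leq j\leq2$. So the non-unital algebra $\mathfrak n$ generated by $X_0,X_1,X_2$ satisfies $\mathfrak n^4=0$. As $z$ commutes with $g$, the group $\langle\Lambda,c\rangle$ contains
\begin{align*}
\tau&=c^{-1}gcg^{-1}=u^{-1}\cdot gug^{-1}=1+A, & A&=X_1-X_0,\\
\tau'&=g\tau g^{-1}=1+B, & B&=X_2-X_1 .
\end{align*}
We have $AB=0$ and $A^2=-X_1X_0\neq0$. Because $\mathfrak n^4=0$, the triple group commutator is given by the corresponding Lie bracket:
$$t=[[\tau,\tau'],\tau]=1+[[A,B],A]=1-BA^2=1+X_2X_1X_0=1+M^3f(-1)^2\,v_2\otimes\varphi_0 .$$
Thus $t$ is a transvection, and it commutes with the unipotent element $\tau$ since $t-1\in\mathfrak n^3$. The square of $\log t$ is zero, while $(\log\tau)^2=A^2\neq0$. So $\log t$ and $\log\tau$ are linearly independent, and $\langle t,\tau\rangle\cong\Z^2$. As $\Lambda$ is Zariski dense, Theorem \ref{venky} applies.
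\end{proof}

\begin{proof}[Proof of (ii)]
We work modulo $p\in S$, where $c=u=1+v\otimes\varphi$ and $v_0,\dots,v_{n-1}$ is a basis. The image of $\langle\Lambda,c\rangle$ contains all $1+X_j$. For $1\leq j\leq n-1$, the element $1+X_j$ fixes $v_j,\dots,v_{n-1}$ and sends $v_{j-1}$ to $v_{j-1}+f(-1)v_j$. So these $n-1$ elements lie in the lower unitriangular group $U$ of this basis, and they generate $U/[U,U]$. Since $U$ is nilpotent, they generate $U$. Now $U$ contains all transvections of the form $1+v_{n-1}\otimes\psi$. Conjugating by powers of $g$, we obtain all those of the form $1+v_j\otimes\psi$. Among them are all the elementary matrices, which generate $SL_n(\F_p)$.
\end{proof}

\begin{proof}[Proof of (iii)]
Let $w$ lie in a proper free factor. We may assume that $w$ is cyclically reduced. If $w\in\Lambda$, then \eqref{growth} is part of (S1). Otherwise, after a cyclic permutation,
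$$w=x^{e_1}\lambda_1x^{e_2}\lambda_2\cdots x^{e_m}\lambda_m,\qquad|w|_c=\sum_{i=1}^m(1+|\lambda_i|),$$
with $e_i=\pm1$ and $\lambda_i\in\Lambda$, the indices being taken modulo $m$. Every triple $(e_i,\lambda_i,e_{i+1})$ is admissible. Indeed, if $e_{i+1}=-e_i$, then $\lambda_i\neq1$ because $w$ is cyclically reduced, and $\lambda_i\notin\langle g\rangle\setminus\{1\}$ by Lemma \ref{blocking}.

We have $c=z+M\,zv\otimes\varphi$ and $c^{-1}=z^{-1}-M\,v\otimes\varphi z^{-1}$. So for each sign $e$,
$$\frac{e\,c^e}{M}\longrightarrow\beta_ev\otimes\varphi\alpha_e\qquad(M\to\infty).$$
Let $\hat v_e$ and $\hat\varphi_e$ be the unit multiples of $\beta_ev$ and $\varphi\alpha_e$, and put $\kappa_e=\|\beta_ev\|\,\|\varphi\alpha_e\|$. By Proposition \ref{margin} there is $0<\varepsilon\leq1$, independent of $M$ and $w$, such that $|\hat\varphi_e(\lambda\hat v_{e'})|\geq\varepsilon\|\lambda\|$ for all admissible triples. We take $M$ so large that, for both signs $e$,
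$$\Bigl\|\frac{e\,c^e}{M\kappa_e}-\hat v_e\otimes\hat\varphi_e\Bigr\|\leq\frac{\varepsilon^2}{16}\qquad\text{and}\qquad M\kappa_e\varepsilon\geq4R .$$
Apply Lemma \ref{pingpong} with $A_i=e_ic^{e_i}/(M\kappa_{e_i})$ and $B_i=\lambda_i/\|\lambda_i\|$. Together with (S1) it gives
$$\sr(\rho(w))\geq\prod_{i=1}^m\frac{M\kappa_{e_i}\varepsilon}{2}\,\|\lambda_i\|\geq\prod_{i=1}^mR^{1+|\lambda_i|}=R^{|w|_c}. \qedhere$$
\end{proof}

This establishes Theorem \ref{last entry}, and with it, by Proposition \ref{implies}, Theorem \ref{main}.

\section{Between Finite and Arithmetic Groups}\label{last}

The construction left the reduction of the tuple modulo $N$ at our disposal, and this yields the second result.

\begin{proof}[Proof of Theorem \ref{second}]
By the CSP, $\Gamma'$ contains some $\Gamma(N_0)$. Use this $N_0$ in Lemma \ref{level}, and use the given $s_1,\dots,s_{k-1}$ in Proposition \ref{first entries}. The resulting tuple $(a_1,\dots,a_{k-1},c)$ is congruent to $(s_1,\dots,s_{k-1},1)$ modulo $N$.
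\end{proof}

Thus every generating tuple of the form $(s_1,\dots,s_{k-1},1)$ is a limit, in the pro-finite topology, of irreducible generating tuples belonging to pairwise distinct Nielsen classes. So no finite quotient of $\Gamma$ can certify that a tuple lies in the class of $(s_1,\dots,s_{k-1},1)$, or even that it is reducible.

We never assumed that $\Gamma$ itself is generated by $k$ elements. Taking $k=d(\widehat\Gamma)+1$, we therefore obtain a sharpening of \eqref{plus3} for these groups.

\begin{cor}
If $n\geq4$ and $\Gamma$ has finite index in $SL_n(\Z)$, then $d(\Gamma)\leq d(\widehat\Gamma)+1$.
\end{cor}

Some assumption on $n$ is needed in Theorem \ref{main}. By Grushko's theorem, every generating tuple of $PSL_2(\Z)=\Z/2\Z*\Z/3\Z$ with at least three entries is reducible.

We close with the case $n=3$, which we cannot decide. There \eqref{zeros} places only $u$ and $gug^{-1}$ in a common unipotent group. Their quotient $\tau$ is a regular unipotent element, and this is not enough for Theorem \ref{venky}. One would get more unipotent elements by taking $z=1$, that is, by using $u$ itself as the last entry. But then ping-pong fails at the subword $xgx$, which does occur in proper free factors. We do not know whether $SL_3(\Z)$ has irreducible generating tuples of unbounded length.

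\begin{thebibliography}{MVW84}

\bibitem[AG08]{AG08} N. Avni and S. Garion, \emph{Connectivity of the product replacement graph of simple groups of bounded Lie rank}, J. Algebra 320 (2008), 945--960.

\bibitem[AGS14]{AGS14} M. Aka, T. Gelander and G. A. Soifer, \emph{Homogeneous number of free generators}, J. Group Theory 17 (2014), 525--539.

\bibitem[BG73]{BG73} Yu. A. Brudnyi and M. I. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. 7 (1973), 345--356.

\bibitem[BMS67]{BMS67} H. Bass, J. Milnor and J.-P. Serre, \emph{Solution of the congruence subgroup problem for $SL_n$ $(n\geq3)$ and $Sp_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES 33 (1967), 59--137.

\bibitem[Eva07]{Eva07} M. J. Evans, \emph{Nielsen equivalence classes and stability graphs of finitely generated groups}, in Ischia Group Theory 2006, World Scientific, 2007, 103--119.

\bibitem[Gil77]{Gil77} R. Gilman, \emph{Finite quotients of the automorphism group of a free group}, Canad. J. Math. 29 (1977), 541--551.

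\bibitem[GK00]{GK00} R. M. Guralnick and W. M. Kantor, \emph{Probabilistic generation of finite simple groups}, J. Algebra 234 (2000), 743--792.

\bibitem[GM16]{GM16} T. Gelander and C. Meiri, \emph{Maximal subgroups of $SL(n,\Z)$}, Transform. Groups 21 (2016), 1063--1078.

\bibitem[KW16]{KW16} I. Kapovich and R. Weidmann, \emph{Nielsen equivalence in a class of random groups}, J. Topol. 9 (2016), 502--534.

\bibitem[LS03]{LS03} A. Lubotzky and D. Segal, \emph{Subgroup growth}, Progress in Mathematics 212, Birkh\"auser, 2003.

\bibitem[LS21]{LS21} A. Lubotzky and R. Slutsky, \emph{On the asymptotic number of generators of high rank arithmetic lattices}, arXiv:2101.07227.

\bibitem[Lub11]{Lub11} A. Lubotzky, \emph{Dynamics of $\Aut(F_n)$ actions on group presentations and representations}, in Geometry, Rigidity, and Group Actions, Univ. Chicago Press, 2011, 609--643.

\bibitem[Mei17]{Mei17} C. Meiri, \emph{Generating pairs for finite index subgroups of $SL(n,\Z)$}, J. Algebra 470 (2017), 420--424.

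\bibitem[Min13]{Min13} Y. N. Minsky, \emph{On dynamics of $\operatorname{Out}(F_n)$ on $PSL_2(\mathbb{C})$ characters}, Israel J. Math. 193 (2013), 47--70.

\bibitem[MM13]{MM13} Y. N. Minsky and Y. Moriah, \emph{Discrete primitive-stable representations with large rank surplus}, Geom. Topol. 17 (2013), 2223--2261.

\bibitem[MS81]{MS81} G. A. Margulis and G. A. Soifer, \emph{Maximal subgroups of infinite index in finitely generated linear groups}, J. Algebra 69 (1981), 1--23.

\bibitem[MVW84]{MVW84} C. R. Matthews, L. N. Vaserstein and B. Weisfeiler, \emph{Congruence properties of Zariski-dense subgroups I}, Proc. London Math. Soc. 48 (1984), 514--532.

\bibitem[Nos81]{Nos81} G. A. Noskov, \emph{Primitive elements in a free group}, Mat. Zametki 30 (1981), 497--500.

\bibitem[Pak01]{Pak01} I. Pak, \emph{What do we know about the product replacement algorithm?}, in Groups and Computation III, de Gruyter, 2001, 301--347.

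\bibitem[PR03]{PR03} G. Prasad and A. S. Rapinchuk, \emph{Existence of irreducible $\R$-regular elements in Zariski-dense subgroups}, Math. Res. Lett. 10 (2003), 21--32.

\bibitem[Sch72]{Sch72} W. M. Schmidt, \emph{Norm form equations}, Ann. of Math. 96 (1972), 526--551.

\bibitem[Sta99]{Sta99} J. R. Stallings, \emph{Whitehead graphs on handlebodies}, in Geometric Group Theory Down Under, de Gruyter, 1999, 317--330.

\bibitem[SV05]{SV05} R. Sharma and T. N. Venkataramana, \emph{Generations for arithmetic groups}, Geom. Dedicata 114 (2005), 103--146; arXiv:math/0409345.

\bibitem[Vas03]{Vas03} A. Vasiu, \emph{Surjectivity criteria for $p$-adic representations}, Pacific J. Math. 209 (2003), 381--398.

\bibitem[Ven87]{Ven87} T. N. Venkataramana, \emph{On Zariski dense subgroups of arithmetic groups}, J. Algebra 108 (1987), 325--339.

\end{thebibliography}

\end{document}
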